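\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{parskip}
\usepackage[colorlinks]{hyperref}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\lct}{\operatorname{lct}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{A stably degenerate plane curve singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

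\begin{document}

\begin{abstract}
We write down a stably degenerate isolated singularity in two variables, the smallest number possible. The proof plays the Hesse configuration against the Sylvester--Gallai theorem. We also show that three is the smallest number of variables in which a whole $\mu$-constant class can be stably degenerate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An isolated hypersurface singularity is called \emph{stably degenerate} when it cannot be made Newton non-degenerate by adding squares of new variables and changing co-ordinates (Definitions \ref{def:nnd} and \ref{def:stable}). Arnol'd asked whether this ever happens \cite[Problems 1975-3, 1976-8]{Arnold}, and McLean and Smith recently showed that it does \cite[Theorem 1.1]{MS}. Their singularity is built from a very general abelian variety of dimension at least $16$. It therefore has at least $18$ variables, and it is not written down explicitly.

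Our main result is that two variables suffice.

\begin{theorem}\label{thm:main}
Let $(a_1,b_1),\ldots,(a_9,b_9)\in\bC^2$ be the flexes of a smooth plane cubic, in affine co-ordinates for which the $a_i$ are distinct and the $b_i$ are distinct. For every integer $L\geq 10^8$, the polynomial
\begin{equation}\label{eq:f}
f(x,y)=\prod_{i=1}^{9}\bigl(y^5-x^7+a_ix^3y^3+b_ix^6y\bigr)^{i}+x^L
\end{equation}
has an isolated singularity at $0$, and this singularity is stably degenerate.
\end{theorem}

A function of one variable is equivalent to a monomial, so the number of variables is optimal. In fact stably degenerate isolated singularities of corank $n$ exist exactly when $n\geq2$ (Corollary \ref{cor:corank}). The coefficients of $f$ can be taken in $\bQ(\sqrt{-3})$ (Example \ref{ex:hesse}).

The last remark of \cite{MS} proposes a stronger kind of result, in which $\mu$-constant deformations are allowed as well. For that problem the threshold is three variables.

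\begin{theorem}\label{thm:mu}
\leavevmode
\begin{enumerate}
\item An isolated singularity, in any number of variables, is stably degenerate if its spectrum is a translate of the spectrum of
\[
f_{23}=x^5+xy^3+z^3-3x^2yz+x^4y.
\]
In particular, no chain of stabilisations, co-ordinate changes and $\mu$-constant deformations makes $f_{23}$ Newton non-degenerate.
\item Every topological type of isolated plane curve singularity contains a germ which is not stably degenerate.
\end{enumerate}
\end{theorem}

Here is the reason for the shape of \eqref{eq:f}. The natural attempt to make $f$ non-degenerate, following Stevens \cite{Stevens}, is to name each of the nine factors by a new variable and to impose the resulting equations with Lagrange multipliers. Setting one multiplier to zero turns $y^5-x^7$ into a free variable $S$. The factors then define nine surfaces $S+a_ix^3y^3+b_ix^6y=0$, and three of these meet in the torus when the corresponding points $(a_i,b_i)$ are collinear.

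We show that \emph{any} convenient non-degenerate polynomial $G$ stably equivalent to $f$ has a co-ordinate which behaves like that multiplier (Lemmas \ref{lem:coordinate} and \ref{lem:factor}). It follows that, when the coefficients of $G$ are perturbed, the nine points move in such a way that collinear triples stay collinear (Lemma \ref{lem:persist}). We can make the coefficients algebraically independent, and then the field they generate embeds in $\bR$. This gives a real Hesse configuration, which the Sylvester--Gallai theorem forbids.

The idea of moving $G$ among the polynomials with its Newton polyhedron, and of exploiting the field of definition of that family, comes from \cite{MS}. The polynomial $f_{23}$ is due to Stevens \cite{Stevens}, who conjectured that it is stably degenerate. He also conjectured that a $\mu$-constant stratum can contain both stably degenerate and stably non-degenerate functions; Theorems \ref{thm:main} and \ref{thm:mu}(2) show that this happens already for plane curves. An earlier preprint of Gourevitch and Kerner \cite{GK} announced plane curve examples, but its criterion does not hold as stated.\footnote{A general linear combination of $ux,uy,uz,x^2y^2z^3,x^8,y^8$ is non-degenerate. It is stably equivalent to a plane curve of multiplicity $7$ having three singular branches with distinct tangents, contrary to \cite[Corollary 1.2]{GK}.}

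All functions below are complex. We have not tried to optimise the numerical constants.

\section{Basic Definitions}

\begin{defn}\label{def:nnd}
A \emph{weight} is a vector $w$ of positive rational numbers, which assigns the degree $w_k$ to the variable $x_k$. For a non-zero power series $G(x_1,\ldots,x_N)$, its \emph{order} $w(G)$ is the least degree of its monomials, and its \emph{initial form} $\ini_wG$ is the sum of its terms of that degree. We call $G$ \emph{(Newton) non-degenerate} if none of its initial forms has a critical point in $(\bC^*)^N$. We call it \emph{convenient} if it contains a pure power of every variable \cite{Kou}.
\end{defn}

Initial forms of a non-degenerate polynomial are non-degenerate, and so are its non-zero restrictions to co-ordinate subspaces.

\begin{defn}\label{def:stable}
Two germs are \emph{equivalent} if they differ by a change of co-ordinates at $0$. A \emph{stabilisation} of a germ is its sum with a non-degenerate quadratic form in new variables. Germs with equivalent stabilisations are \emph{stably equivalent}, and a germ is \emph{stably degenerate} if it is not stably equivalent to a non-degenerate one.
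\end{defn}

For isolated singularities, finite determinacy shows that formal and convergent co-ordinate changes lead to the same notion.

\begin{defn}\label{def:present}
Let $G(x_1,\ldots,x_N)$ be a germ of multiplicity at least $2$ whose Hessian in the variables $x_{n+1},\ldots,x_N$ is invertible at $0$. The equations $\partial_kG=0$, $k>n$, define a smooth germ $X$, which is a graph $x_k=\xi_k(x_1,\ldots,x_n)$. Put $\xi_k=x_k$ for $k\leq n$. We say that $G$ \emph{presents} the germ $g=G(\xi)$.
\end{defn}

By the Morse lemma with parameters, $G$ is then equivalent to a stabilisation of $g$. The chain rule gives $\partial_kg=(\partial_kG)(\xi)$ for $k\leq n$, and likewise for the derivative in any parameter on which $G$ depends. In particular, restriction to $X$ identifies the Milnor algebras of $G$ and $g$.

\begin{lemma}\label{lem:reduce}
Let $f$ be an isolated singularity in $n$ variables, of multiplicity at least $3$, which is not stably degenerate. Then $f$ is stably equivalent to a convenient non-degenerate polynomial $G$. The Hessian of $G$ has an $n$-dimensional kernel, and if $x_1,\ldots,x_n$ are linearly independent on this kernel then $G$ presents a germ equivalent to $f$.
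\end{lemma}

\begin{proof}
Take a non-degenerate series stably equivalent to $f$, and add $\sum c_kx_k^M$ with $M$ large and the $c_k$ general. Each of the finitely many new initial forms has the shape $c_kx_k^M+h$ for some $k$. If it has a critical point in the torus, then it vanishes there by Euler's identity, so $-c_k$ is a critical value of $h/x_k^M$. A general choice avoids this. Now truncate in high degree. By finite determinacy, neither step changes the equivalence class.

The subspace $x_1=\cdots=x_n=0$ is complementary to the kernel, so the Hessian is invertible on it. The rest is the uniqueness statement in the splitting lemma \cite[Theorem I.2.47]{GLS}.
\end{proof}

The same argument shows that a general linear combination of given monomials is non-degenerate. The next lemma is a variant, with parameters, of Yoshinaga's description of non-degeneracy by integral closure \cite{Yos}.

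\begin{lemma}\label{lem:ineq}
Let $G=\sum_{\alpha\in\Sigma}c_\alpha x^\alpha$ be a non-degenerate polynomial with $G(0)=0$ and all $c_\alpha\neq0$. For $\tau\in\bC^\Sigma$ put $G_\tau=\sum(c_\alpha+\tau_\alpha)x^\alpha$. There is a constant $C$ such that, for $(x,\tau)$ near $0$,
\begin{equation}\label{eq:ineq}
\max_{\alpha\in\Sigma}|x^\alpha|\leq C\Bigl(|G_\tau(x)|+\sum_{k\geq2}|x_k\partial_kG_\tau(x)|\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
By the valuative criterion \cite[Th\'eor\`eme 2.1]{LT}, it is enough to compare orders of vanishing along a holomorphic arc $(x(t),\tau(t))$ through $0$. We may assume that some $x^\alpha$ is not identically zero on the arc. If $x_k(t)\not\equiv0$, let $p_kt^{w_k}$ be its leading term. For the other $k$, put $p_k=1$ and take $w_k$ so large that $H=\ini_wG$ does not involve $x_k$.

Every $x^\alpha$ has order at least $d=w(G)$ on the arc. The coefficients of $t^d$ in $G_\tau$ and $x_k\partial_kG_\tau$ are $H(p)$ and $p_k\partial_kH(p)$. If these vanished for all $k\geq2$, Euler's identity would make $p$ a critical point of $H$. So the right side of \eqref{eq:ineq} has order $d$.
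\end{proof}

\section{Construction of the Singularity}

The nine flexes of a smooth cubic form the \emph{Hesse configuration}: the line through any two of them contains exactly one more. Apart from the distinctness of the $a_i$ and of the $b_i$, this is all that we use about them.

\begin{example}\label{ex:hesse}
The flexes $[X:Y:Z]$ of the Fermat cubic are the cyclic permutations of $[0:1:-\omega]$, where $\omega^3=1$. One may take
\[
(a,b)=\Bigl(\frac{Y-2X}{6X-5Y+Z},\ \frac{Y-3X}{6X-5Y+Z}\Bigr).
\]
Indeed, $a$ and $b$ are the projections from $[1:2:4]$ and $[1:3:9]$. Neither point lies on a line joining two flexes, since those lines are the co-ordinate lines and the lines $X+\omega Y+\omega'Z=0$ with $\omega^3=\omega'^3=1$.
\end{example}

Until the end of Section \ref{sec:proof}, we write
\[
U=y^5-x^7,\qquad E=10^7,
\]
and $\nu$ is the weight $\nu(x)=5$, $\nu(y)=7$. The only monomials of degree $35$ are $y^5$ and $x^7$. The only ones of degrees $36$ and $37$ are $x^3y^3$ and $x^6y$ respectively. Under the substitution
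\begin{equation}\label{eq:sub}
x=t^5,\qquad y=t^7(1+\eta),
\end{equation}
the $\nu$-order of a series in $x,y$ becomes its order in $t$.

To leave room for changes of co-ordinates, consider any germ
\begin{equation}\label{eq:g}
g=\prod_{i=1}^9V_i^{\,i}+W^L,\qquad \nu\bigl(V_i-U-a_ix^3y^3-b_ix^6y\bigr)\geq38,\quad \nu(W-x)>5.
\end{equation}
Since $1+\cdots+9=45$, its initial form is $U^{45}$, of degree $1575$. After \eqref{eq:sub}, the function $t^{-35}V_i$ is a unit times $\eta-\beta_i(t)$, where $\beta_i(t)=-a_it/5+O(t^2)$.

\begin{lemma}\label{lem:roots}
The equation $t^{-1575}g=0$ has $45$ Puiseux roots $\eta(t)$ tending to $0$, all simple. They fall into nine groups. The $i$th group has $i$ members, each congruent to $\beta_i$ modulo $t^E$. Roots in different groups differ in order exactly $1$. The germ $g$ has an isolated singularity.
\end{lemma}

\begin{proof}
Up to a unit, the equation is
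\[
\prod_l(\eta-\beta_l)^l+t^{5L-1575}\cdot(\text{unit})=0,
\]
and $\beta_i-\beta_l$ has order $1$ for $i\neq l$. In the variables $(t,\eta-\beta_i)$, the Newton polygon has an edge from $(45-i,i)$ to $(5L-1575,0)$ which carries only two terms. This edge gives $i$ simple roots, for which $\eta-\beta_i$ has order $(5L-1620+i)/i>E$. These account for all $45$ roots. Since $\ini_\nu g=U^{45}$, every branch of $g=0$ arises from such a root. Hence $g$ is reduced.
\end{proof}

\section{Initial Forms of Presentations}

This section applies to arbitrary presentations. We first record what happens when the weights are compatible with the Hessian.

\begin{lemma}\label{lem:scale}
Suppose that $w(G)=d$ and that $G^0=\ini_wG$ presents a germ $g^0$, with graph $\xi^0$. Then $G$ presents a germ $g$, with graph $\xi$. We have $w(\xi_k)\geq w_k$ and $w(g)\geq d$, and the parts of these degrees are $\xi^0_k$ and $g^0$. Moreover, the equations $\partial_kG^0=0$, $k>n$, define the graph of the polynomial map $\xi^0$ in the whole of $\bC^N$.
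\end{lemma}

\begin{proof}
We may take $w$ integral. The family $t^{-d}G(t^{w_1}x_1,\ldots,t^{w_N}x_N)$ is holomorphic in $t$ and equals $G^0$ at $t=0$. Apply the implicit function theorem to it. The last assertion holds near $0$, and hence everywhere by homogeneity.
\end{proof}

Non-degeneracy guarantees that compatible weights exist.

\begin{lemma}\label{lem:initial}
Let a non-degenerate polynomial $G$ present $g(x_1,\ldots,x_n)\neq0$. Let $v$ be an integral weight on $x_1,\ldots,x_n$, put $d=v(g)$, and assume that every $v_k<d/2$. Then $v$ extends to a weight $w$ on all the variables such that $w(G)=d$ and $\ini_wG$ presents $\ini_vg$.
\end{lemma}

\begin{proof}
Put $e_k=v(\xi_k)\in(0,\infty]$. Apply Lemma \ref{lem:ineq}, with $\tau=0$, to the arc in $X$ above $(p_1t^{v_1},\ldots,p_nt^{v_n})$ for general $p_k$. It shows that every monomial of $G$ has $e$-degree at least $d$. Let $\delta_k$ be the least $e$-degree of a monomial of $\partial_kG$, and set
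\[
I=\{k:e_k<d/2\},\qquad I'=I\setminus\{1,\ldots,n\},\qquad J=\{k:\delta_k<d/2\}.
\]
The set $I$ contains $1,\ldots,n$, and it is disjoint from $J$ because $e_k+\delta_k\geq d$. Define
\[
w_k=e_k\quad(k\in I),\qquad w_k=d-\delta_k\quad(k\in J),\qquad w_k=d/2\quad\text{otherwise}.
\]
For $k\notin I$ we have $w_k\geq d/2$ and $w_k\geq d-\delta_k$. Considering monomials with no factor, one factor, or at least two factors outside $I$, we find $w(G)\geq d$. Let $G^0$ be the part of $G$ of degree $d$.

For $k\in J$, the terms of $G^0$ which involve $x_k$ add up to $x_k\psi_k$, where $\psi_k$ is the part of $\partial_kG$ of $e$-degree $\delta_k$. It involves only the variables in $I$. As $\partial_kG$ vanishes on $X$, the polynomial $\psi_k$ vanishes on the graph
\[
X^0=\{x_l=\ini_v\xi_l \text{ for } l\in I'\}\subset\bC^I.
\]
Choose $p\in X^0\cap(\bC^*)^I$. We claim that the differentials $d\psi_k(p)$, $k\in J$, are linearly independent. Suppose that $\sum_{k\in T}u_k\,d\psi_k(p)=0$ with $T\neq\emptyset$ and all $u_k\neq0$. Then $\sum_{k\in T}x_k\psi_k$ has a critical point in the torus. But this is an initial form of $G$, as one sees by lowering each $w_k$, $k\in T$, by the same small amount. This proves the claim.

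The $d\psi_k(p)$ vanish on the tangent space of the graph $X^0$, so the matrix $(\partial_l\psi_k(p))_{k\in J,\,l\in I'}$ has rank $|J|$. Hence there is an injection $\iota:J\to I'$ such that $x_{\iota(k)}$ occurs in $\psi_k$. In particular $e_{\iota(k)}\leq\delta_k$.

On the other hand, a non-zero term of the Hessian determinant of $G$ in $x_{n+1},\ldots,x_N$ is given by a permutation $\pi$ for which every $x_lx_{\pi(l)}$ occurs in $G$. For $l\in I'$ we get $\delta_{\pi(l)}\leq e_l$, so $\pi$ injects $I'$ into $J$. Therefore $|I'|=|J|$ and $\sum_{I'}e_l=\sum_J\delta_k$, which means that
\[
\sum_{k>n}w_k=(N-n)d/2.
\]
For every such $\pi$, the inequalities $w_l+w_{\pi(l)}\geq d$ must then all be equalities. So $G^0$ has the same Hessian determinant as $G$, and Lemma \ref{lem:scale} completes the proof.
\end{proof}

The independence claim in this proof is a form of the Cayley trick \cite{DK}. It also controls the critical locus of a weighted homogeneous presentation.

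\begin{lemma}\label{lem:ci}
Let $H$ be a weighted homogeneous non-degenerate polynomial which presents $R^K$, where $R(x_1,x_2)$ is irreducible and $K\geq3$. Let $Z$ be the critical locus of $H$; this is the curve $R=0$ in the graph $X$. Let $A$ be the set of $k$ such that $x_k$ vanishes on $Z$, and put
\[
\psi_k=\partial_kH|_{\{x_l=0,\ l\in A\}},\qquad B=\{k:\psi_k\neq0\}.
\]
\begin{enumerate}
\item We have $B\subset A$, and $H\equiv\sum_{k\in B}x_k\psi_k$ modulo $(x_l:l\in A)^2$.
\item The differentials $d\psi_k$, $k\in B$, are independent along $Z\setminus0$, and the $\psi_k$ generate the ideal of $Z$ in $\bC[x_l:l\notin A]$.
\item Some co-ordinate restricts on $X$ to a non-zero constant multiple of $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $Z\setminus0$ is a single orbit of the weighted $\bC^*$-action. So the co-ordinates outside $A$ are non-zero at every $p\in Z\setminus0$. If the restriction of $H$ to $\{x_l=0,\ l\in A\}$ were non-zero, it would be an initial form of $H$ with a critical point in the torus. This proves (1).

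Let $\emptyset\neq T\subset B$. Add $2$ to the weights of the variables in $T$, and $3$ to those in $A\setminus T$. The initial form of $H$ becomes $\sum_{k\in T}x_k\psi_k$. As in the previous proof, it follows that the $d\psi_k(p)$ are independent. Inside $\{x_l=0,\ l\in A\}$, the common zeros of the $\psi_k$ are the critical points of $H$, that is, the points of $Z$. Thus the $\psi_k$ define a generically reduced complete intersection supported on $Z$. A complete intersection has no embedded points, so it is reduced. This proves (2).

By (2), the ideal of $Z$ in $\bC^N$ is generated by the $x_l$, $l\in A$, together with the partial derivatives of $H$. On $X$ this ideal becomes $(R)$, the partial derivatives become multiples of $R^2$, and $x_l$ becomes $Rq_l$ with $q_l$ weighted homogeneous. So one of the $q_l$ is a non-zero constant.
\end{proof}

\section{A Distinguished Co-ordinate}

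From here to the end of Section \ref{sec:proof}, we assume that the polynomial \eqref{eq:f} is not stably degenerate, and we fix $G$ as in Lemma \ref{lem:reduce}.

\begin{lemma}\label{lem:coordinate}
After renumbering and rescaling the variables of $G$, and adding a common constant to the $b_i$, the following hold with $x=x_1$ and $y=x_2$.
\begin{enumerate}
\item $G$ presents a germ $g$ of the form \eqref{eq:g}.
\item The weight $\nu$ extends to a weight $w$ such that $w(G)=1575$ and $G^0=\ini_wG$ presents $U^{45}$.
\item In the notation of Lemma \ref{lem:ci} for $H=G^0$, there is $j\in B$ such that $\psi_j$ has degree $35$ and $U-\psi_j$ lies in the ideal generated by the other $\psi_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Begin with any numbering for which $G$ presents a germ equivalent to $f$. The lowest homogeneous part of this germ is $\ell^{225}$ for a linear form $\ell$. Apply Lemma \ref{lem:initial} with $v=(1,1)$, and then Lemma \ref{lem:ci}(3). We obtain a co-ordinate $x_k$ whose restriction to $X$ has a non-zero multiple of $\ell$ as its linear part.

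Let $\mathfrak n$ be the maximal ideal of the Milnor algebra of $G$, so that $\mathfrak n/\mathfrak n^2$ is dual to the kernel of the Hessian. The line $\bC\ell\subset\mathfrak n/\mathfrak n^2$ does not depend on the numbering, since it consists of the elements whose $224$th power vanishes in $\mathfrak n^{224}/\mathfrak n^{225}$. Renumber so that $y=x_2$ is the co-ordinate just found and $x,y$ form a basis of $\mathfrak n/\mathfrak n^2$. Then $G$ presents a germ $f\circ\Phi$ whose lowest homogeneous part is a multiple of $y^{225}$. After rescaling $x$ and $y$, we have
\[
\Phi(x,y)=(x+cy,\ y)+(\text{terms of $\nu$-degree at least }10).
\]
Up to degree $37$, the only effect of $\Phi$ on the nine factors in \eqref{eq:f} is to replace $b_i$ by $b_i-7c$. This gives (1), and (2) follows from Lemma \ref{lem:initial}.

Neither $x$ nor $y$ vanishes on the critical locus $Z$ of $G^0$. By Lemma \ref{lem:ci}(2), we can write $U=\sum_{k\in B}h_k\psi_k$, with $h_k$ homogeneous of degree $35-w(\psi_k)$. On the graph of $\xi^0$, each $\psi_k$ becomes a multiple $Uq_k$ of $U$. Hence $1=\sum h_k(\xi^0)q_k$, and some $h_j$ is a non-zero constant. Rescaling $x_j$ makes this constant $1$, which gives (3).
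\end{proof}

Translating the $b_i$ does not affect our hypotheses on the nine points. Note that $j\geq3$. We write $p$ for the point of $Z$ with $x=y=1$.

\begin{defn}
Let $s$ be a new variable and let $G_\tau$ be as in Lemma \ref{lem:ineq}. For $\tau$ near $0$, we write $F_\tau(x,y,s)$ for the germ presented by $G_\tau+sx_j$ when $x_3,\ldots,x_N$ are eliminated.
\end{defn}

Thus $F_0(x,y,0)=g$, and on the graph of the eliminated variables we have
\begin{equation}\label{eq:derivs}
\partial_yF_\tau=\partial_2G_\tau,\qquad \partial_sF_\tau=x_j,\qquad \partial F_\tau/\partial\tau_\alpha=x^\alpha .
\end{equation}
Give $s$ the weight $35$. Then $sx_j$ has degree $1575$, so Lemma \ref{lem:scale} applies to $G_\tau+sx_j$. In particular $F_\tau$ has order $1575$ for the weight $(5,7,35)$.

\section{Approximate Factorisation}

We now show that the product structure of $g$ survives in $F_\tau$, up to high order. The first step is an equisingularity argument by discriminants, in the manner of Zariski.

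\begin{lemma}\label{lem:cluster}
The initial form of $F_0$ for the weight $(5,7,35)$ is $(s+U)^{45}$. Let $P_\tau$ be the Weierstrass polynomial of $F_\tau$ with respect to $s$, which has degree $45$. There are $\rho_1,\ldots,\rho_9\in t^{35}\bC\{t,\eta,\tau\}$ such that, under \eqref{eq:sub}:
\begin{enumerate}
\item $P_\tau\equiv\prod_i(s+\rho_i)^i$ modulo $t^E$;
\item $\rho_i-\rho_l$ is $t^{36}$ times a unit for $i\neq l$;
\item $\rho_i(t,\beta_i(t),0)\equiv0$ modulo $t^E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=t^{35}\sigma$ and $\Psi(t,\eta,\sigma,\tau)=t^{-1575}F_\tau$. This function is holomorphic near $0$, and $\Psi(0,\eta,0,0)$ has order $45$ in $\eta$.

We claim that $\Psi$ and $\partial_\eta\Psi$ have no common zero near $0$ with $t\neq0$. Let $m$ be a monomial of $\psi_j$. Then $x_jm$ is a monomial of $G$, and $m(p)\neq0$. By Lemma \ref{lem:scale}, on the graph $m$ is $t^{35}$ times a unit of $\bC\{t,\eta,\sigma,\tau\}$. So $|s|\leq C'|\sigma||m|$ for some constant $C'$. At a common zero we have
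\[
G_\tau=x_j\partial_jG_\tau=-sx_j,\qquad \partial_kG_\tau=0\quad(k\neq1,j).
\]
Lemma \ref{lem:ineq} then gives
\[
\max_\alpha|x^\alpha|\leq2C|sx_j|\leq2CC'|\sigma|\max_\alpha|x^\alpha|.
\]
For small $\sigma$ this forces all the monomials of $G$ to vanish. One of them is a power of $x=t^5$, so the claim follows.

The $45$ small roots $\eta_\kappa$ of $\Psi$ therefore form an unramified cover of the region $t\neq0$ in a small polydisc. Hence they are holomorphic functions of $(t^{1/n},\sigma,\tau)$ for some $n$. A difference $\eta_\kappa-\eta_{\kappa'}$ vanishes only on $t=0$, so it is a power of $t^{1/n}$ times a unit. The exponent can be read off at $\sigma=\tau=0$, where Lemma \ref{lem:roots} applies. So the roots fall into groups of sizes $1,\ldots,9$, and the exponent of $t$ is at least $E$ within a group and exactly $1$ between groups. In particular all the roots coincide at $t=0$.

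Next we find the initial form $F^0$ of $F_0$, which is presented by $G^0+sx_j$. By Lemma \ref{lem:ci}(2), the equations
\[
x_l=0\quad(l\in A),\qquad \psi_k=0\quad(k\in B\setminus\{j\})
\]
define a smooth surface near $p$, on which $x$ and $\psi_j$ are local co-ordinates. Set $s=-\psi_j$ on this surface. By Lemma \ref{lem:ci}(1), the function $G^0+sx_j$ and its derivatives in $x_1,\ldots,x_N$ vanish there. Also $s+U=0$ there, by Lemma \ref{lem:coordinate}(3). So $F^0$ vanishes on an open subset of the surface $s+U=0$. Since the $45$ roots coincide at $t=0$, it vanishes there with multiplicity $45$. Comparing degrees, and setting $s=0$, we get $F^0=(s+U)^{45}$.

It follows that $\partial_\sigma\eta_\kappa(0)\neq0$. We can therefore write
\[
\eta-\eta_\kappa=(\text{unit})\cdot\bigl(\sigma-\sigma_\kappa(t^{1/n},\eta,\tau)\bigr).
\]
Substituting $\sigma=\sigma_{\kappa'}$ shows that $\sigma_\kappa-\sigma_{\kappa'}$ is a unit times the same power of $t$ as $\eta_\kappa-\eta_{\kappa'}$. The $45$ distinct functions $t^{35}\sigma_\kappa$ are the roots of $P_\tau$. Let $-\rho_i$ be their mean over the $i$th group. Changing the determination of $t^{1/n}$ permutes the groups, and so fixes each of them, because their sizes differ. Thus $\rho_i$ is holomorphic in $t$. Properties (1) and (2) follow from the exponents found above. For (3), note that $\sigma_\kappa(t^{1/n},\eta,0)$ is a unit times $\eta-\eta_\kappa(t^{1/n},0,0)$, and use Lemma \ref{lem:roots}.
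\end{proof}

The functions $\rho_i$ are defined only near the cusp $U=0$, whereas we shall need information far from it. The next lemma supplies this, using once more that the exponents in \eqref{eq:f} are distinct. Use \eqref{eq:sub} to form the subring
\[
\cA=\bC[[x,y]]+t^E\bC[[t,\eta]]\ \subset\ \bC[[t,\eta]].
\]
Orders and leading terms in the lemma are taken with respect to $t$.

\begin{lemma}\label{lem:poly}
Let $\rho_1,\ldots,\rho_9\in\bC[[t,\eta]]$. Suppose that $\rho_i-\rho_l$ has order $36$ for $i\neq l$, and that $\prod_i(s+\rho_i)^i\in\cA[s]$. Then each $\rho_i$ is congruent modulo $t^{1700}$ to a polynomial in $x$ and $y$.
\end{lemma}

\begin{proof}
For a polynomial $h(s)$ put $\Tr h=\sum_l l\,h(\rho_l)$. By Newton's identities, $\Tr$ maps $\cA[s]$ into $\cA$. Hence
\[
\Delta=\det\bigl(\Tr s^{k+l}\bigr)_{0\leq k,l\leq8}=9!\prod_{i<l}(\rho_i-\rho_l)^2
\]
lies in $\cA$. It has order $72\cdot36$. Let
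\[
q=\prod_l(s-\rho_l),\qquad M=\sum_l\frac{l\,q}{s-\rho_l}.
\]
Cramer's rule, applied to the equations $\Tr(s^kq)=0$ for $0\leq k\leq8$, shows that $\Delta q\in\cA[s]$. Since $M$ is the polynomial part of $q\sum_{k\geq0}(\Tr s^k)s^{-k-1}$, we also have $\Delta M\in\cA[s]$.

Fix $i$. As $M(\rho_l)=l\,q'(\rho_l)$, the polynomial
\[
h=\Delta^8\prod_{l\neq i}(M-l\,q')\in\cA[s]
\]
vanishes at $\rho_l$ for $l\neq i$, while $D=h(\rho_i)$ has order $8(72+8)\cdot36=23040$. Taking the trace of $h\cdot(s-r)^k$, we conclude that
\begin{equation}\label{eq:conductor}
D(\rho_i-r)^k\in\cA\qquad\text{for all } r\in\bC[x,y],\ k\geq0.
\end{equation}

Suppose that $\rho_i-r$ has order $n<1700$, with leading term $\phi$, and let $D_0$ be the leading term of $D$. For $k\leq5000$ we have $23040+kn<E$. So by \eqref{eq:conductor}, $D_0\phi^k$ is a $\nu$-homogeneous polynomial in $x,y$. The cases $k=0,1$ show that $\phi\in\bC(x,y)$. The polynomial $D_0$ has at most $23040/5<5000$ irreducible factors, counted with multiplicity, so the case $k=5000$ shows that $\phi$ has no denominator. Replacing $r$ by $r+\phi$ increases $n$. Start from $r=0$ and repeat.
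\end{proof}

\begin{lemma}\label{lem:factor}
There are a linear combination $U_\tau$ of $y^5$ and $x^7$, and numbers $a_i(\tau),b_i(\tau)$, all holomorphic in $\tau$ near $0$, with the following properties.
\begin{enumerate}
\item $a_i(0)=a_i$ and $b_i(0)=b_i$.
\item The initial form of $P_\tau$ for the weight $(5,7,35)$ is $(s+U_\tau)^{45}$.
\item In the variables $x$, $y$ and $S=s+U_\tau$, the initial form of $P_\tau$ for the weight $(2,3,15)$ is
\begin{equation}\label{eq:arr}
\prod_{i=1}^9\bigl(S+a_i(\tau)x^3y^3+b_i(\tau)x^6y\bigr)^i .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a small $\tau$. By Lemmas \ref{lem:cluster} and \ref{lem:poly}, $\rho_i$ is congruent modulo $t^{1700}$ to a polynomial
\[
r_i=U_\tau+a_i(\tau)x^3y^3+b_i(\tau)x^6y+(\text{terms of $\nu$-degree at least }38).
\]
Here $U_\tau$ has degree $35$, and it is independent of $i$ by Lemma \ref{lem:cluster}(2). The displayed coefficients are linear combinations of Taylor coefficients of $\rho_i$ in $(t,\eta)$, so they are holomorphic in $\tau$. As a polynomial in $s$, the difference $P_\tau-\prod(s+r_i)^i$ has coefficients of $\nu$-order at least $1700$. This gives (2), and shows that $U_0=U$.

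For $\tau=0$, the series $r_i-V_i$ has $\nu$-order at least $36$. By Lemma \ref{lem:cluster}(3), it vanishes to order at least $1700$ along $\eta=\beta_i(t)$. There is only one monomial in each of the degrees $36$ and $37$, so neither can occur in $r_i-V_i$. This gives (1).

Finally, the $(2,3)$-degree of a monomial in $x,y$ is at least $2/5$ of its $\nu$-degree. So the undisplayed terms of $r_i$ have $(2,3)$-degree greater than $15$. Likewise the terms of $P_\tau-\prod(s+r_i)^i$, written in $x,y,S$, have degree at least $680>45\cdot15$. This gives (3).
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

It remains to use the non-degeneracy of $G$ on the hyperplane $x_j=0$.

\begin{lemma}\label{lem:persist}
If three of the points $(a_i(\tau),b_i(\tau))$ are collinear for $\tau=0$, then they are collinear for all $\tau$ near $0$.
\end{lemma}

\begin{proof}
Consider a point $(x,y,s,\tau)$ near $0$ at which $\partial_yF_\tau=\partial_sF_\tau=0$. By \eqref{eq:derivs}, the corresponding point of the graph has $x_j=0$, $G_\tau=F_\tau$, and $\partial_kG_\tau=0$ for $k\neq1,j$. Apply Lemma \ref{lem:ineq} to $G|_{x_j=0}$. The monomials which involve $x_j$ vanish at our point, so we obtain
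\begin{equation}\label{eq:logbound}
|\partial F_\tau/\partial\tau_\alpha|\leq C|F_\tau|\qquad\text{for all }\alpha\in\Sigma,
\end{equation}
with $C$ independent of the point.

Let $i,k,l$ be the three indices. In a plane with co-ordinates $(\theta,\zeta)$, consider the nine lines defined by
\[
\lambda_h=\zeta+a_h(\tau)\theta+b_h(\tau),\qquad h=1,\ldots,9.
\]
For $\tau=0$ they have distinct slopes, and those numbered $i,k,l$ meet at a point $(\theta_0,\zeta_0)$ which lies on none of the others. We have $\theta_0\neq0$ because $b_i\neq b_k$. Choose a branch of $\sqrt\theta$ near $\theta_0$ and substitute
\[
x=t^2,\qquad y=t^3\sqrt\theta,\qquad s=t^{15}\zeta\sqrt\theta-U_\tau(x,y).
\]
By Lemma \ref{lem:factor}(3), the function $\Theta=t^{-675}F_\tau$ is holomorphic in $(t,\theta,\zeta,\tau)$ near $(0,\theta_0,\zeta_0,0)$. Its restriction $\Theta_0$ to $t=0$ is a unit times $\lambda_i^i\lambda_k^k\lambda_l^l$.

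For $t\neq0$, the critical points of $\Theta$ in $(\theta,\zeta)$ correspond to those of $F_\tau$ in $(y,s)$. At such a point, the derivative in $\tau$ does not depend on which of these pairs is held fixed. So \eqref{eq:logbound} gives $|\partial\Theta/\partial\tau_\alpha|\leq C|\Theta|$ there. A Morse critical point of $\Theta_0(\cdot,\cdot,\tau)$ persists for small $t$. Letting $t\to0$, we find that at every such point
\begin{equation}\label{eq:limit}
|\partial\Theta_0/\partial\tau_\alpha|\leq C|\Theta_0| .
\end{equation}

Choose multiples $v_1$ of $\lambda_i$ and $v_2$ of $\lambda_k$, by non-vanishing functions of $\tau$, such that $\lambda_l=\delta(\tau)-v_1-v_2$. The three points are collinear exactly when $\delta(\tau)=0$. Suppose that $\delta\not\equiv0$, and restrict $\tau$ to a line through $0$ on which $\delta\not\equiv0$. With $v_1=\delta u_1$ and $v_2=\delta u_2$, we have
\[
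\Theta_0=\delta^{\,i+k+l}\,e(\delta u_1,\delta u_2,\tau)\,u_1^iu_2^k(1-u_1-u_2)^l
\]
for a unit $e$. The function $u_1^iu_2^k(1-u_1-u_2)^l$ has a critical point at $(i,k)/(i+k+l)$, with non-zero value. It is a Morse point, since the logarithm has negative definite Hessian on the real triangle. As $\delta(0)=0$, the implicit function theorem gives a Morse critical point of $\Theta_0$ for each small $\tau\neq0$, with critical value
\[
\varphi(\tau)=\delta(\tau)^{i+k+l}\cdot(\text{a holomorphic unit}).
\]
Then $\varphi'/\varphi$ has a pole at $0$. But \eqref{eq:limit} says that $\varphi'/\varphi$ is bounded. Hence $\delta\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The singularity is isolated by Lemma \ref{lem:roots}. Suppose that it is not stably degenerate, and keep the notation above. Choose a small $\tau$ for which the coefficients $c_\alpha+\tau_\alpha$ of $G_\tau$ are algebraically independent over $\bQ$, and let $\bK$ be the field they generate. The nine points $(a_i(\tau),b_i(\tau))$ are distinct and not all collinear, since these are open conditions. By Lemma \ref{lem:persist}, the line through any two of them contains a third.

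The formal implicit function theorem and Weierstrass preparation hold over $\bK$. So $F_\tau$ and $P_\tau$ have coefficients in $\bK$. By Lemma \ref{lem:factor}, the same is true of $U_\tau$, and then of the product \eqref{eq:arr}. The irreducible factors of this product have distinct multiplicities, so each is fixed by every automorphism of $\bC$ over $\bK$. Hence all the $a_i(\tau)$ and $b_i(\tau)$ lie in $\bK$.

The field $\bK$ is a finitely generated, purely transcendental extension of $\bQ$, so it embeds in $\bR$. We obtain nine points of $\bR^2$, not all collinear, such that no line contains exactly two of them. The Sylvester--Gallai theorem \cite{AZ} states that no finite subset of $\bR^2$ has these properties.
\end{proof}

\section{Allowing $\mu$-Constant Deformations}

In three variables, Lemma \ref{lem:ineq} gives a more direct obstruction. Write
\[
f_0=x^5+xy^3+z^3-3x^2yz .
\]
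This has degree $15$ for the weight $(3,4,5)$, and it is singular along the curve $(t^3,t^4,t^5)$.

\begin{lemma}\label{lem:cubic}
Let $h(x,y,z)$ have order at least $16$ for the weight $(3,4,5)$, and suppose that $f_0+h$ has an isolated singularity. Then $g=f_0+h+u_1^3+\cdots+u_r^3$ is stably degenerate for every $r\geq0$.
\end{lemma}

\begin{proof}
We have
\[
t^{-15}g(t^3,t^4b,t^5c,0)=1+b^3+c^3-3bc+O(t),
\]
and for $t=0$ the right side has a Morse critical point at $b=c=1$, with value $0$. Continuing this point in $t$ gives an arc $\gamma$ in $\{u=0\}$ on which $x,y,z$ have orders $3,4,5$. On $\gamma$, the function $g$ has order at least $16$, and all its partial derivatives vanish except possibly $\partial_xg$. By the chain rule, $\partial_xg$ has order at least $13$.

Suppose that a non-degenerate polynomial $G$ presents a germ equivalent to $g$. Identify the graph $X$ with the domain of $g$. On $X$, each $\partial_kG$ lies in the Jacobian ideal of $g$, and each $x_k$ lies in the maximal ideal. So by Lemma \ref{lem:ineq}, every monomial of $G$ has order at least $16$ on $\gamma$.

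The tangent space $T_0X$ is the kernel of the Hessian of $G$. Hence the quadratic part of $G$ vanishes to order at least $4$ on $X$, and the cubic part of $G$ restricts on $T_0X$ to the cubic part of $g$. This is non-zero on $\{u=0\}$. So $G$ contains a cubic monomial each of whose three factors has a non-zero linear part in $x,y,z$. Each factor has order at most $5$ on $\gamma$, because terms of higher degree have order at least $6$. The monomial therefore has order at most $15$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:corank}
A stably degenerate isolated singularity of corank $n$ exists if and only if $n\geq2$.
\end{corollary}

\begin{proof}
Isolated singularities of corank at most $1$ are stably equivalent to monomials. For $n=2$ use Theorem \ref{thm:main}, and for $n\geq3$ use Lemma \ref{lem:cubic} with $h=x^4y$.
\end{proof}

We shall use the following standard facts about an isolated singularity $g$ in $N$ variables.
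\begin{itemize}
\item Its spectrum is symmetric about $N/2$, is shifted by $1/2$ when a square is added, and is constant in $\mu$-constant families \cite{Var,Ste}. The spectrum determines $\mu$, the eigenvalues of the monodromy, and the log canonical threshold $\lct(g)$ \cite[\S9]{Kol}.
\item For any weight $w$, with $d=w(g)$, we have $\lct(\ini_wg)\leq\lct(g)\leq\sum w_k/d$ \cite[\S8]{Kol}. If all $w_k<d$, the weighted B\'ezout inequality gives $\mu(g)\geq\prod(d/w_k-1)$, with equality when $\ini_wg$ has an isolated singularity.
\item The Lefschetz number $\Lambda_m$ of the $m$th power of the monodromy is the Euler characteristic of the space of $m$-jets of arcs $\gamma$ at $0$ with $g(\gamma(t))\equiv t^m$ modulo $t^{m+1}$ \cite[Theorem 1.1]{DL}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:mu}(1)]
The Milnor number of $f_{23}$ is $23$.\footnote{The curve $\partial_yf_{23}=\partial_zf_{23}=0$ consists of the double line $x=z^2=0$, a smooth branch, and the arc $\gamma$ above. These meet $\partial_xf_{23}=0$ with multiplicities $6$, $4$ and $13$.} Let $g$ be as in the statement. After stabilising both to the same number of variables, $g$ and $f_{23}$ have the same spectrum. We show that $g$ is stably equivalent to a germ $f_0+h$ as in Lemma \ref{lem:cubic}. The formulas for $\Lambda_m$ below apply to $f_{23}$ too, and give $\Lambda_3=3$, $\Lambda_4=0$ and $\Lambda_5=5$ in that case.

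\emph{The quadratic part.} If it has rank $r$, then $\Lambda_2=1-(-1)^r$. So $g$ has odd corank, as $f_{23}$ does. The corank is less than $5$, since $\mu<2^5$. We may therefore take $g$ to be a function of three variables with the spectrum of $f_{23}$. Then $\lct(g)=\lct(f_{23})\leq4/5$. This excludes corank $1$, where the threshold is $1$. So $g$ has no quadratic part.

\emph{The cubic part.} As $\Lambda_3=3$, the cubic part is non-zero. If it defines the reduced curve $D\subset\bP^2$, then $\Lambda_3=3\chi(\bP^2\setminus D)$, so $\chi(D)=2$. The cubic is thus cuspidal, or a conic with a secant line, or a triple line. In the first two cases its threshold is $5/6$ or $1$, which is too large. So we may take the cubic part to be $z^3$.

\emph{The quartic part.} Let $b(x,y)$ be its restriction to $z=0$. Then $0=\Lambda_4=\chi(\{b=1\})$. Hence $b$ is zero or has exactly two distinct linear factors, and we may take $b$ to be $0$, $x^2y^2$ or $xy^3$. If $b=0$, the weight $(2,2,3)$ gives $\mu\geq49/2$. If $b=x^2y^2$, the weight $(3,3,4)$ gives $\lct(g)\geq\lct(z^3+x^2y^2)=5/6$. So $b=xy^3$.

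If $x^3z$ occurred in $g$, the initial form for the weight $(6,7,9)$ would be $z^3+xy^3+cx^3z$ with $c\neq0$. This has an isolated singularity, so $\mu$ would be $20$. Therefore $x^3z$ does not occur, and the initial form of $g$ for the weight $(3,4,5)$ is
\begin{equation}\label{eq:345}
z^3+xy^3+c_1x^2yz+c_2x^5 .
\end{equation}

\emph{The quintic part.} A jet counted by $\Lambda_5$ has a velocity $(\dot x,\dot y,0)$ with $\dot x\dot y=0$. The jets with $\dot y\neq0$ form the product of $\bC^*$ with an affine space, and so contribute $0$. The others are cut out by $c_2\dot x^5=1$. As $\Lambda_5=5$, we have $c_2\neq0$, and we may rescale to make $c_2=1$.

The form \eqref{eq:345} has no critical point on $x=0$ other than the origin. On $x=1$ it is the Hesse cubic $1+y^3+z^3+c_1yz$, which is smooth unless $c_1^3=-27$. If it were smooth we would have $\mu=22$. So after multiplying $z$ by a cube root of unity, \eqref{eq:345} is $f_0$. Lemma \ref{lem:cubic} now applies.
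\end{proof}

\begin{remark}
Stevens \cite{Stevens} conjectured more precisely that every function stably equivalent to $f_{23}$ has Newton number less than $23$. This follows as well. The Newton number is at most $\mu$, with equality for convenient non-degenerate functions \cite{Kou}. Suppose that it equals $23$, and add high powers of the variables to make the function convenient. A general pencil through the resulting function, with the same Newton polyhedron, is then a $\mu$-constant deformation to non-degenerate functions. This contradicts Theorem \ref{thm:mu}(1).
\end{remark}

The second part of Theorem \ref{thm:mu} uses Stevens' multipliers, which he applied to irreducible curves in \cite{Stevens}; see \cite{CPS} for related re-embeddings. Since we need only one germ of each topological type, we can choose the coefficients to be general.

\begin{proof}[Proof of Theorem \ref{thm:mu}(2)]
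We use sequences of key polynomials \cite[Chapters 2 and 3]{FJ}. These have the form
\begin{equation}\label{eq:skp}
K_0=x,\qquad K_1=y,\qquad K_{k+1}=K_k^{n_k}-\theta_k\prod_{l<k}K_l^{m_{kl}},\qquad \theta_k\in\bC^*,
\end{equation}
where the exponents satisfy numerical conditions which do not involve the $\theta_k$. Every branch transverse to $x=0$ is approximated to any order by the last term of such a sequence. The last term is irreducible, and its topological type depends only on the exponents. The intersection number of the last terms of two sequences depends only on their exponents and on the length of their common initial segment.

A given topological type is therefore represented by a product of last terms of finitely many sequences. Suppose first that there are at least two branches. Introduce variables $z_K,u_K$ for each polynomial $K\neq x,y$ in these sequences, using the same variables along common initial segments, and put $z_x=x$, $z_y=y$. The relation \eqref{eq:skp} expresses $K$ through two monomials $M_K,M'_K$ in the earlier $z$ variables. Let
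\[
G=c\prod_{K\text{ last}}z_K+\sum_{K\neq x,y}u_K\bigl(c_Kz_K+c'_KM_K+c''_KM'_K\bigr),
\]
with general coefficients. Then $G$ is non-degenerate.

The equations $\partial G/\partial u_K=0$ are triangular in the $z_K$. So the Hessian in the new variables is invertible, and $G$ presents the product obtained by solving these equations. Up to non-zero constant factors, the solutions form sequences \eqref{eq:skp} with the original exponents and with new $\theta_k$. As the coefficients are general, these sequences separate at the same places as before. Hence the presented germ has the given topological type.

For a single branch, stop the sequence after its last step with $n_k>1$, which does not change the type. Omit the two variables of the last term $K$, and replace the product in $G$ by $c'_KM_K+c''_KM'_K$. The same argument applies.
\end{proof}

\begin{remark}
We do not know whether $23$ is the least Milnor number of a stably degenerate singularity. Nor do we know whether a stably degenerate plane curve can have rational coefficients; the proof of Theorem \ref{thm:main} needs a configuration of points which cannot be realised over $\bQ$.
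\end{remark}

\end{document}
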